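\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}

\title[The elements $\beta_{sp^n/j}$]{The secondary periodic elements $\beta_{sp^n/j}$ for $j<p^n-p^{n-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55Q45, 55Q51, 55T15}
\keywords{stable homotopy groups of spheres, Adams--Novikov spectral sequence, divided beta family, periodic self-maps}

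\begin{abstract}
Let $p\geqslant 5$. We prove that the generalized Moore spectrum $S^0/(p,v_1^j)$ has a $v_2^{p^n}$ self-map whenever $j<p^n-p^{n-1}$. Hence $\beta_{sp^n/j}$ survives in the Adams--Novikov spectral sequence for these $j$ and all $s,n\geqslant 1$. The previously established range of $j$ grows like $2^n$, and the statement is false for $j=p^n$. As an application, we determine which of the modules $BP_*/(p,v_1^j,v_2^k)$ are realizable when $p^{n-1}<j<p^n-p^{n-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p\geqslant 5$, put $q=2p-2$, and localize all spectra at $p$. We are concerned with the Adams--Novikov spectral sequence ($ANSS$)
\[
Ext^{*,*}_{BP_*BP}(BP_*,BP_*)\Longrightarrow \pi_*S^0 .
\]

Its $1$-line survives and detects the image of $J$. Its $2$-line was computed by Miller, Ravenel and Wilson \cite{MRW}, and contains nonzero classes
\[
\beta_{sp^n/j}\in Ext^{2,(sp^n(p+1)-j)q}_{BP_*BP}(BP_*,BP_*),\qquad s\geqslant 1,\quad 1\leqslant j\leqslant p^n .
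\]
Here $\beta_{sp^n/j}$ is the image of $v_2^{sp^n}\in BP_*/(p,v_1^j)$ under two connecting homomorphisms. (The generators in \cite{MRW} include correction terms, which vanish for $j<p^n-p^{n-1}$.) The basic question is which of these classes survive.

Let $M$ be the mod $p$ Moore spectrum, and let $M(1,j)$ be the cofiber of $v_1^j:\Sigma^{jq}M\to M$. A \emph{$v_2^k$ self-map} is a map $\Sigma^{k(p+1)q}M(1,j)\to M(1,j)$ which induces multiplication by $v_2^k$ on $BP_*/(p,v_1^j)$. Such a map makes $\beta_{sk/j}$ a permanent cycle for every $s$. Toda \cite{Toda67} for $n=1$, and Ravenel \cite{Rav78} for all $n\geqslant1$, showed that $\beta_{p^n/p^n}$ supports a differential. So $M(1,p^n)$ has no $v_2^{p^n}$ self-map. In the positive direction, survival has been established in the following cases.

Smith \cite{Smith} treated $j=1$. Oka \cite{Oka75} treated $\beta_{sp/j}$ for $j\leqslant p-1$, and also for $j=p$ when $s\geqslant 2$.

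Oka \cite{Oka77,Oka83} treated $\beta_{sp^n/j}$ for $j\leqslant 2^{n-1}(p-1)$, and for $j\leqslant 2^{n-1}p$ when $s\geqslant 2$.

Shimomura \cite{Shi} treated $\beta_{sp^2/j}$ for $j\leqslant p^2-2$. Hong and Wang \cite{HW} extended this to $j=p^2-1$.

For $n\geqslant 3$, the established ranges known to us all come from Oka's doubling argument, which passes from $v_2^k$ on $M(1,j)$ to $v_2^{pk}$ on $M(1,2j)$. Starting from the results for $n=2$, it reaches at most $j=2^{n-2}(p^2-1)$.

Lin \cite{Lin90}, \cite[\S8]{Lin07} derived the survival of $\beta_{sp^n/j}$ for all $j<p^n$ from the survival of $h_0h_{n+1}$ in the classical Adams spectral sequence. The latter was announced by Cohen and Goerss \cite{CG}, but Minami found an error in their proof (see \cite{HK}). Another argument for it is offered in \cite{Lin07}. However, the later papers \cite{Shi,HW} treat the question as unsettled, and \cite{HW} conjectures that $\beta_{p^n/p^n-1}$ does not survive for $n\geqslant3$. We follow them in regarding it as open, and we use none of these claims.

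Our main result gives a range of the right order of magnitude for every $n$.

\begin{thmA}
Let $p\geqslant 5$, $n\geqslant 1$ and $1\leqslant j<p^n-p^{n-1}$. Then $M(1,j)$ has a $v_2^{p^n}$ self-map.
\end{thmA}

\begin{propB}
Let $p\geqslant 5$, $s,n\geqslant 1$ and $1\leqslant j<p^n-p^{n-1}$. Then $\beta_{sp^n/j}$ survives to $E_\infty$ in the $ANSS$, and it detects an element of order $p$ in $\pi_{(sp^n(p+1)-j)q-2}S^0$.
\end{propB}

This enlarges the established range for every $n\geqslant 3$. At $p=5$, for example, the bound on $j$ rises from $48$ to $99$ for $n=3$, and from $96$ to $499$ for $n=4$. As $n$ grows, the proportion of the indices $j\leqslant p^n$ that is covered tends to $1-1/p$, whereas it previously tended to $0$.

For most $j$, Theorem A gives the best possible exponent of $v_2$.

\begin{corC}
Let $p\geqslant 5$, $n,k\geqslant1$ and $p^{n-1}<j<p^n-p^{n-1}$. The following are equivalent:
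\begin{enumerate}
\item[(i)] $p^n$ divides $k$;
\item[(ii)] $M(1,j)$ has a $v_2^k$ self-map;
\item[(iii)] $BP_*/(p,v_1^j,v_2^k)$ is the $BP$-homology of a finite spectrum.
\end{enumerate}
\end{corC}

{\bf Remark.} We do not reach the full range $j<p^n$. In particular we do not decide $\beta_{p^n/p^n-1}$ for $n\geqslant 3$. For $n\leqslant 2$ the results quoted above cover more values of $j$ than ours.

The proof needs no $Ext$ computation in high stems. Let $T(1)$ be Ravenel's spectrum, with $BP_*T(1)=BP_*[t_1]$. Modulo $p$, the top cell $t_1^{p^{n+1}}$ splits off a long stunted skeleton of $T(1)$, much as in James periodicity. We carry this cell to the Moore spectrum by realizing division with remainder by the monic polynomial
\[
\eta_R(v_2)/v_1=t_1^p-v_1^{p-1}t_1+v_2/v_1 ,
\]
while keeping track of the order of the poles in $v_1$. The skeleta of $T(1)$ and the operations on them come from Ravenel's method of infinite descent \cite[Chapter 7]{Rav}, and a similar filtration is central to \cite{DHS}. Passing through the cofiber of $\beta_1$ and returning by the relation $v_1^2\beta_1=0$ is an idea of Shimomura \cite{Shi}; the related identity $\alpha_2\beta_1=0$ is used in \cite{HW}.

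Section 2 introduces the filtered Moore spectrum which records the poles. Section 3 constructs operations on $T(1)$, including a difference operator $\nabla$. Section 4 proves the division theorem and shows that classes killed by $\nabla$ descend to $M(1,j)$. Section 5 produces such a class and proves the results above.

\section{Filtered spectra and the filtered Moore spectrum}

Identities between maps are meant up to homotopy. A \emph{ring} is unital, associative and commutative up to homotopy. We write $h$ for the $BP$-Hurewicz map.

For $0<i<2pq-4$, the group $\pi_iS^0$ vanishes unless $i\equiv-1 \bmod q$, $i=pq-2$ or $i=(p+1)q-3$ \cite[Theorem 4.4.20]{Rav}. Hence
\begin{align}
\pi_iM&=0\quad\text{if } i<pq-2 \text{ and } i\not\equiv 0,-1 \bmod q,\label{sparse}\\
\pi_{(p+2)q-2}M&=0.\label{beta}
\end{align}
The spectrum $M$ is a ring \cite{Toda71}, and its self-map $v_1$ is multiplication by a class $v_1\in\pi_qM$.

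\begin{lemma}\label{hur}
Let $E$ be a bounded below spectrum of finite type, with $BP_*E$ concentrated in degrees $eq$, $e\geqslant -1$. For $i\leqslant p$, the map $h$ is an isomorphism from $\pi_{iq}E$ to the group of primitives in $BP_{iq}E$.
\end{lemma}

\begin{proof}
By the reduced cobar complex, the $ANSS$ for $E$ has $E_2^{a,b}=0$ unless $q\mid b$ and $b\geqslant (a-1)q$. A nonzero class of positive filtration in stem $iq$, or a nonzero target of a differential on $E_r^{0,iq}$, would therefore have $a\geqslant q$ and $(a-1)q\leqslant b\leqslant iq+a$. This gives $(i+1)q\geqslant a(q-1)\geqslant q(q-1)$, so $i\geqslant 2p-4>p$.
\end{proof}

A \emph{filtered spectrum} $\bP$ is a diagram $\cdots\to\bP_k\to\bP_{k+1}\to\cdots$ indexed by $\Z$. Filtered spectra form a stable symmetric monoidal $\infty$-category under the convolution smash product; see \cite[\S3.1]{Lurie}. We put $\bP(a)_k=\bP_{k-a}$. The structure maps give $\tau:\bP(1)\to\bP$, and
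\[
\bP/\tau^j=\bP\wedge S^0/\tau^j,\qquad (\bP/\tau^j)_k=\bP_k/\bP_{k-j}.
\]
An ordinary spectrum $E$ is regarded as the filtered spectrum which is $E$ in levels $k\geqslant0$ and is zero below. Then $[E(a),\bP]=[E,\bP_a]$ and $E(a)\wedge E'(b)=(E\wedge E')(a+b)$. Every $\bP$ has a telescope presentation, namely a cofiber sequence
\begin{equation}\label{tel}
\bigvee_k\bP_k(k+1)\longrightarrow\bigvee_k\bP_k(k)\longrightarrow\bP ,
\end{equation}
whose first map is the difference of $\tau$ and the maps $\bP_k(k+1)\to\bP_{k+1}(k+1)$.

We shall use the following form of cellular approximation.

\begin{lemma}\label{cell}
Let $\bP$ and $\bQ$ be filtered spectra with colimits $P$ and $Q$, and let $\bC_k$ be the cofiber of $\bQ_k\to Q$. Suppose there is an integer $c$ such that, for every $k$,
\begin{enumerate}
\item[(a)] $\bP_k$ is a finite complex with cells in dimensions $eq$, $e\leqslant pk+c$;
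\item[(b)] $\pi_i\bC_k=0$ for $i<(pk+c)q$ and for $i=(pk+c)q+1$.
\end{enumerate}
Then $[\bP,\bQ]\to[P,Q]$ is injective. Its image consists of the maps for which all the composites $\bP_k\to P\to Q\to \bC_k$ are null.
\end{lemma}

\begin{proof}
The groups $[\Sigma\bP_k,\bC_k]$, $[\Sigma\bP_k,\bC_{k+1}]$ and $[\Sigma^2\bP_k,\bC_{k+1}]$ vanish by (a) and (b). By \eqref{tel}, it follows that $[\Sigma\bP,\bC]=0$ and that $[\bP,\bC]$ injects into $\prod_k[\bP_k,\bC_k]$. Now use the exact sequence
\[
[\Sigma\bP,\bC]\to[\bP,\bQ]\to[P,Q]\to[\bP,\bC].\qedhere
\]
\end{proof}

Define the \emph{filtered Moore spectrum} $\bM$ by $\bM_k=\Sigma^{-kq}M$ for all $k\in\Z$, with structure maps $v_1$. Put $L=v_1^{-1}BP_*/p$. Then
\[
BP_*\bM_k=v_1^{-k}BP_*/p\subset L,\qquad (\bM/\tau^j)_k=\Sigma^{-kq}M(1,j).
\]

\begin{proposition}\label{ring}
The filtered spectrum $\bM$ is a ring, the inclusion $M\to\bM$ of level $0$ is a ring map, and the induced product on $BP$-homology is that of $L$.
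\end{proposition}

\begin{proof}
By \eqref{tel}, $\bM^{\wedge \ell}$ is built from layers numbered $0\leqslant i\leqslant \ell$, where layer $i$ is a wedge of objects $\Sigma^{i-kq}M^{\wedge \ell}(k+i)$. For such a summand,
\begin{equation}\label{layer}
[\Sigma^{d}\Sigma^{i-kq}M^{\wedge \ell}(k+i),\bM]=[\Sigma^{iq+i+d}M^{\wedge \ell},M].
\end{equation}

We first construct the product. On layer $0$ of $\bM\wedge\bM$, use the product $\mu$ of $M$ on each summand. The obstructions to extending over layer $1$ are $v_1\mu-\mu(v_1\wedge1)$ and $v_1\mu-\mu(1\wedge v_1)$, which vanish since $M$ is a ring. The obstructions to extending over layer $2$ lie in $[\Sigma^{2q+1}M\wedge M,M]$, which is zero by \eqref{sparse}.

Now let $1\leqslant i\leqslant \ell\leqslant3$ and $d=0$. The group \eqref{layer} is built from the groups $\pi_{iq+e}M$ with $1\leqslant e\leqslant 6$. They vanish by \eqref{sparse}, because $6\leqslant q-2$ and $3q+6<pq-2$. So a map $\bM^{\wedge \ell}\to\bM$ with $\ell\leqslant3$ is determined by its restriction to layer $0$. The unit, commutative and associative laws for $\bM$ therefore follow from those for $M$. The remaining assertions hold by construction.
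\end{proof}

A map $\phi:\bA\to\bB\wedge M$ has linear extensions $\bA\wedge M\to\bB\wedge M$ and $\bA\wedge\bM\to\bB\wedge\bM$, formed using the products of $M$ and $\bM$. We denote both by $\phi$. They are compatible with the ring map $M\to\bM$.

\section{Operations on the Ravenel spectrum $T(1)$}

Let $T=T(1)$. It is a connective ring with $BP_*T=BP_*[t]\subset BP_*BP$ as a comodule algebra, where $t=t_1$ \cite[Theorem 6.5.1]{Rav}. It has one cell in each dimension $eq$, $e\geqslant0$. Let $T_e$ be its $eq$-skeleton, with $T_e=0$ for $e<0$. Then $BP_*T_e$ is free on $1,t,\dots,t^e$. We put $X=T_{p-1}$.

The following operations are standard. We include the construction because we need their relations as identities between maps of spectra.

\begin{lemma}\label{ops}
There are maps $r_i:T\to\Sigma^{iq}T$ for $i\geqslant0$, with $r_0=1$, such that
\[
r_i\mu=\sum_{a+b=i}\mu(r_a\wedge r_b),\qquad r_ar_b=\binom{a+b}{a}r_{a+b}.
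\]
On $BP$-homology, $r_i(t^e)=\binom{e}{i}t^{e-i}$.
\end{lemma}

\begin{proof}
The element $1\otimes t-t\otimes1\in BP_q(T\wedge T)$ is primitive. By Lemma \ref{hur} it is the image of a unique class $\sigma\in\pi_q(T\wedge T)$, and $\mu_*\sigma=0$. The powers of $\sigma$ define a map of left $T$-modules
\[
\bigvee_{i\geqslant0}\Sigma^{iq}T\longrightarrow T\wedge T.
\]
It is an isomorphism on $BP$-homology, hence an equivalence. For connectivity reasons the wedge is also the product. Let the $r_i$ be the components of the inclusion $T\to T\wedge T$ of the right factor. In symbols, $1\otimes x=\sum_i r_i(x)\sigma^i$.

This gives the formula on $BP$-homology, and applying $\mu$ gives $r_0=1$. The formula for $r_i\mu$ says that the inclusion is a ring map.

Finally, let $\sigma_{12},\sigma_{23},\sigma_{13}\in\pi_q(T^{\wedge3})$ be the three images of $\sigma$. Lemma \ref{hur} gives $\sigma_{13}=\sigma_{12}+\sigma_{23}$. Over its first factor, $T^{\wedge3}$ is free on the monomials $\sigma_{12}^a\sigma_{23}^b$. Expanding the inclusion of the third factor in two ways gives
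\[
\sum_{a,b}r_ar_b(x)\,\sigma_{12}^a\sigma_{23}^b=\sum_i r_i(x)\,(\sigma_{12}+\sigma_{23})^i,
\]
and we compare components.
\end{proof}

Using the map $(r_i):T\to\bigvee_i\Sigma^{iq}T$, define
\begin{align*}
\psi&=\sum_{i\geqslant0}v_1^ir_i:T\to T\wedge M,\\
\nabla&=\sum_{i\geqslant1}v_1^{i-1}r_i:T\to\Sigma^qT\wedge M,\\
U&=\sum_{i=1}^{p-1}\frac{1}{i}\,v_1^{i-1}r_{i-1}:T\to T\wedge M .
\end{align*}
On $BP$-homology,
\begin{equation}\label{diff}
\nabla f(t)=\frac{f(t+v_1)-f(t)}{v_1},\qquad U(t^e)=t^e+(\text{lower powers of }t).
\end{equation}
Lemma \ref{ops} gives the identities
\begin{align}
\nabla(xy)&=\nabla(x)\psi(y)+x\nabla(y),\label{leib}\\
r_i\nabla&=\nabla r_i,\label{comm}\\
\nabla|_X&=Ur_1|_X.\label{onX}
\end{align}
Here \eqref{leib} is an identity between maps $T\wedge T\to\Sigma^qT\wedge M$. For \eqref{onX}, note that $r_{i-1}r_1=ir_i$, and that every map $X\to\bigvee_{i\geqslant p}\Sigma^{iq}T$ is null.

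We filter $T$ and $X$ in two ways each:
\begin{align*}
\bT_k&=T_{pk}, & \bX_k&=T_{\min(pk,\,p-1)},\\
\bT'_k&=T_{pk-2}, & \bX'_k&=T_{\min(pk-2,\,p-1)}.
\end{align*}
Let $\iota:\bX\to\bT$ and $\iota':\bX'\to\bT'$ be the inclusions. The cell $t^e$ appears in level $\lceil e/p\rceil$ of $\bT$ and in level $\lceil (e+2)/p\rceil$ of $\bT'$.

\begin{proposition}\label{lift}
Fix $n\geqslant1$ and put $r=r_{p^n}$. The product of $T$ and the maps $\psi$, $U$, $r$, $\nabla$ have unique filtered lifts
\begin{gather*}
\bT\wedge\bT\to\bT,\qquad \bT\wedge\bT'\to\bT',\qquad\bT'\wedge\bT\to\bT',\\
\psi:\bT\to\bT\wedge M,\qquad U:\bT'\to\bT'\wedge M,\\
r:\bT\to\Sigma^{p^nq}\bT(p^{n-1}),\qquad r:\bT'\to\Sigma^{p^nq}\bT'(p^{n-1}),\\
\nabla:\bT\to\Sigma^q\bT'\wedge M .
\end{gather*}
These lifts satisfy \eqref{leib} and $r\nabla=\nabla r$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{cell}, with $c=-2$ when the source involves $\bT'$ and with $c=0$ otherwise. For every map except $\nabla$, the spectrum $\bC_k$ has no homotopy below dimension $(pk+c+1)q$. So the lift exists and is unique.

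Now take $c=0$, and let the target be
\[
\Sigma^q\bT'\wedge M\qquad\text{or}\qquad \Sigma^{(p^n+1)q}\bT'(p^{n-1})\wedge M .
\]
Then $\bC_k$ either has no homotopy below dimension $(pk+1)q$, or is obtained from $\Sigma^{pkq}M$ by attaching cells of dimension at least $(pk+1)q$. Since $\pi_1M=0$, Lemma \ref{cell} applies. Hence filtered maps from $\bT$, $\bX$ or $\bT\wedge\bT$ to these targets are determined by their colimits.

A map $T_{pk}\to\bC_k$ is null if it vanishes on $H_{pkq}(-;\Z/p)$. For $\nabla$, this homomorphism is given by the coefficient of $t^{pk-1}$ in $\nabla(t^{pk})$, which is $pk\equiv 0 \bmod p$. So $\nabla$ lifts. The two identities hold because they hold on colimits.
\end{proof}

\begin{lemma}\label{fib}
There is a map $\partial:\bX\to\Sigma^q\bX'$ with $\nabla\iota=U\iota'\partial$, whose fiber $\bF$ lies in a cofiber sequence
\[
S^{pq-2}(2)\longrightarrow S^0\longrightarrow\bF .
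\]
The composite $S^0\to\bF\to\bX$ is the inclusion of the bottom cell.
\end{lemma}

\begin{proof}
For dimensional reasons, $r_1|_X$ factors through a map $X/S^0\to\Sigma^qT_{p-2}$. This map is an equivalence, since $r_1(t^e)=et^{e-1}$ and $0<e<p$. By the definitions of $\bX$ and $\bX'$ there are cofiber sequences
\[
S^0\to\bX\to (X/S^0)(1),\qquad T_{p-2}(1)\to\bX'\to S^{(p-1)q}(2).
\]
Let $\partial$ be the composite $\bX\to(X/S^0)(1)\simeq\Sigma^qT_{p-2}(1)\to\Sigma^q\bX'$. The octahedral axiom gives a cofiber sequence $S^0\to\bF\to S^{pq-1}(2)$, as required.

By \eqref{onX}, the maps $\nabla\iota$ and $U\iota'\partial$ from $\bX$ to $\Sigma^q\bT'\wedge M$ agree on colimits. They are therefore equal, as in the preceding proof.
\end{proof}

\section{A division theorem}

Put $\bR=\bT\wedge\bM$ and $\bR'=\bT'\wedge\bM$. Propositions \ref{ring} and \ref{lift} give products $\bR\wedge\bR\to\bR$, $\bR\wedge\bR'\to\bR'$ and $\bR'\wedge\bR\to\bR'$. Since $\bM$ is a ring, the linear extensions $\psi:\bR\to\bR$ and $\nabla:\bR\to\Sigma^q\bR'$ still satisfy \eqref{leib}.

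The filtered $BP$-modules $BP\wedge\bT$ and $BP\wedge\bT'$ are free on the classes $t^e$. So $BP_*\bR_k$ and $BP_*\bR'_k$ are the free $BP_*/p$-submodules of $L[t]$ with respective bases
\begin{equation}\label{basis}
\{v_1^{\lceil e/p\rceil-k}\,t^e\}_{e\geqslant0},\qquad \{v_1^{\lceil (e+2)/p\rceil-k}\,t^e\}_{e\geqslant0}.
\end{equation}
The basis elements with $e<p$ span $BP_*(\bX\wedge\bM)_k$ and $BP_*(\bX'\wedge\bM)_k$ respectively. The products induce multiplication of polynomials, and $\nabla$ and $U$ act $L$-linearly by \eqref{diff}.

\begin{lemma}\label{w}
There is a class $w\in\pi_{pq}\bR_1$ such that
\[
h(w)=t^p-v_1^{p-1}t+v_1^{-1}v_2\qquad\text{and}\qquad \nabla w=0\in\pi_{(p-1)q}\bR'_1 .
\]
\end{lemma}

\begin{proof}
The polynomial lies in $BP_{pq}\bR_1$ by \eqref{basis}. It is primitive, because its product with $v_1$ is the reduction mod $p$ of the primitive element $\eta_R(v_2)\in BP_*BP$. By \eqref{basis}, both $\bR_1$ and $\bR'_1$ satisfy the hypothesis of Lemma \ref{hur}. So $w$ exists. The polynomial is invariant under $t\mapsto t+v_1$, so $h(\nabla w)=0$ by \eqref{diff}. Lemma \ref{hur} now gives $\nabla w=0$.
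\end{proof}

We also write $w$ for the monic polynomial $h(w)\in L[t]$.

\begin{theorem}\label{div}
There are maps $\rho:\bR\to\bX\wedge\bM$ and $\rho':\bR'\to\bX'\wedge\bM$ such that
\[
(\partial\wedge1)\rho=\rho'\nabla .
\]
On $BP$-homology, $\rho$ sends a polynomial to its remainder on division by $w$.
\end{theorem}

\begin{proof}
Let $W$ denote left multiplication by $w$, both as a map $\Sigma^{pq}\bR(1)\to\bR$ and as a map $\Sigma^{pq}\bR'(1)\to\bR'$. By \eqref{leib} and Lemma \ref{w}, we have $\nabla W=W\nabla$. Define
\begin{align*}
\Phi&:\bigvee_{a\geqslant0}\Sigma^{apq}(\bX\wedge\bM)(a)\longrightarrow\bR,\\
\Phi'&:\bigvee_{a\geqslant0}\Sigma^{apq}(\bX'\wedge\bM)(a)\longrightarrow\bR'
\end{align*}
to be $W^a(\iota\wedge1)$ and $W^aU(\iota'\wedge1)$ respectively on the $a$-th summand. Lemma \ref{fib} gives, summand by summand,
\begin{equation}\label{square}
\nabla\Phi=\Phi'\circ\bigvee_a(\partial\wedge1).
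\end{equation}

We claim that $\Phi$ and $\Phi'$ are equivalences. In level $k$, the $BP$-homology of the $a$-th summand of the source of $\Phi$ has basis $v_1^{\lceil e/p\rceil-k+a}t^e$, $0\leqslant e<p$. The map $\Phi$ multiplies this element by $w^a$. The result lies in $BP_*\bR_k$ and has leading term
\[
v_1^{\lceil (pa+e)/p\rceil-k}\,t^{pa+e}.
\]
As $(a,e)$ varies, these leading terms run exactly once through the first basis in \eqref{basis}. So $BP_*\Phi$ is unitriangular in every level, and hence is an isomorphism. The same argument applies to $\Phi'$, with $e+2$ in place of $e$ inside the ceilings, because $U$ preserves leading terms. In each level the sources and targets are bounded below. This proves the claim.

Let $\rho$ and $\rho'$ be $\Phi^{-1}$ and $\Phi'^{-1}$ followed by projection to the summand $a=0$. The required identity follows from \eqref{square}. On $BP$-homology, $\Phi^{-1}$ writes a polynomial as $\sum_a w^af_a$ with $\deg f_a<p$, and $\rho$ selects $f_0$.
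\end{proof}

For every $j\geqslant1$, the bottom cell of $\bX$ induces an inclusion
\begin{equation}\label{const}
BP_*(\bM/\tau^j)_k\subset BP_*(\bX\wedge\bM/\tau^j)_k .
\end{equation}
Its image is the summand $e=0$ in \eqref{basis}.

\begin{theorem}\label{descent}
Let $d$ be even, and let $y\in\pi_d(\bR/\tau^j)_k$ satisfy $\nabla y=0$ in $\pi_{d-q}(\bR'/\tau^j)_k$. Then there is a class $x\in\pi_d(\bM/\tau^j)_k$ with $h(x)=h(\rho y)$ under the inclusion \eqref{const}.
\end{theorem}

\begin{proof}
By Theorem \ref{div}, $(\partial\wedge1)\rho y=0$. So $\rho y$ lifts to a class
\[
z\in\pi_d(\bF\wedge\bM/\tau^j)_k .
\]
The cofiber of $S^0\to\bF$ is $S^{pq-1}(2)$, and the $BP$-homology of $S^{pq-1}(2)\wedge\bM/\tau^j$ is concentrated in odd degrees. Hence $h(z)$ is the image of an element $u\in BP_d(\bM/\tau^j)_k$. By Lemma \ref{fib}, the inclusion \eqref{const} sends $u$ to $h(\rho y)$.

The unit $S^0\to\bM$ extends over $\bF$, since the obstruction lies in
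\[
\pi_{pq-2}\bM_2=\pi_{(p+2)q-2}M,
\]
which is zero by \eqref{beta}. The composite $\bF\wedge\bM\to\bM\wedge\bM\to\bM$ is then a retraction onto $S^0\wedge\bM$. Smash this retraction with $S^0/\tau^j$, and let $x$ be the image of $z$. Then $h(x)=u$.
\end{proof}

\section{The proof of Theorem A}

Fix $n\geqslant1$ and $1\leqslant j<p^n-p^{n-1}$. Put $k=p^n$ and $m=p^{n+1}$, and let
\[
Q=(\bT/\tau^j)_k=T_m/T_{m-pj},\qquad Q'=(\bT'/\tau^j)_k=T_{m-2}/T_{m-pj-2}.
\]
The bound on $j$ says that $m-pj\geqslant p^n+p$. So every cell $t^e$ of $Q$ or $Q'$ has $p^n\leqslant e\leqslant m$.

\begin{lemma}\label{y}
There is a class $y\in\pi_{mq}(Q\wedge M)$ such that $h(y)=t^m$ and $\nabla y=0$ in $\pi_{(m-1)q}(Q'\wedge M)$.
\end{lemma}

\begin{proof}
By Proposition \ref{lift}, the operation $r=r_{p^n}$ induces maps
\begin{align*}
r&:Q\longrightarrow\Sigma^{p^nq}\,T_{m-p^n}/T_{m-p^n-pj},\\
r&:Q'\longrightarrow\Sigma^{p^nq}\,T_{m-p^n-2}/T_{m-p^n-pj-2}.
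\end{align*}
In each case $e\mapsto e-p^n$ is a bijection from the cells of the source to the cells of the target. On $BP$-homology and on ordinary homology,
\[
r(t^e)=\binom{e}{p^n}t^{e-p^n}.
\]
For $p^n\leqslant e<m$, the coefficient is congruent mod $p$ to $\lfloor e/p^n\rfloor$, and so is a unit. For $e=m$, it is $p$ times a unit.

It follows that $r$ is an equivalence on $Q'$. The fiber of $r$ on $Q$ has a single nonzero homology group, namely $\Z/p$ in dimension $mq-1$. So this fiber is $\Sigma^{mq-1}M$, and its map to $Q$ is onto $H_{mq}(Q;\Z/p)$. Since $\Sigma^{-1}M$ is the Spanier--Whitehead dual of $M$, this map is adjoint to a class $y\in\pi_{mq}(Q\wedge M)$ with $ry=0$.

After multiplying $y$ by a unit, we have $h(y)=t^m+\sum_{e<m}c_et^e$ with $c_e\in BP_*/p$. The equation $r\,h(y)=0$ forces every $c_e$ to vanish. Finally, $r\nabla y=\nabla ry=0$ by Proposition \ref{lift}. Since $r$ is an equivalence on $Q'$, we conclude that $\nabla y=0$.
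\end{proof}

\begin{proof}[Proof of Theorem A]
Push the class $y$ of Lemma \ref{y} forward along $\bT\wedge M\to\bR$. We obtain $y\in\pi_{mq}(\bR/\tau^j)_k$ with $\nabla y=0$ and $h(y)=t^m$. Since $k$ is a power of $p$, we have in $L[t]$
\[
t^m=w^k+v_1^{(p-1)k}t^k-v_1^{-k}v_2^k .
\]
By \eqref{basis}, the middle term lies in $BP_*\bR_0\subset BP_*\bR_{k-j}$, so it vanishes modulo $\tau^j$. Theorem \ref{div} now gives $h(\rho y)=-v_1^{-k}v_2^k$. Applying Theorem \ref{descent} to $-y$, we obtain
\[
x\in\pi_{mq}(\bM/\tau^j)_k=\pi_{k(p+1)q}M(1,j),
\]
whose Hurewicz image in $BP_*M(1,j)=BP_*/(p,v_1^j)$ is $v_2^k$.

It remains to extend $x$ to a self-map. The filtered spectrum $C=S^0/\tau^j$ is zero in levels $\geqslant j$, while $C(j)$ is built from $S^0(j)$ and $S^1(2j)$. So $[C(j),C]=0$, and $\tau^j$ acts trivially on $C$. Hence $C$ has a product with a right unit, and so does $\bM/\tau^j=\bM\wedge C$. Left multiplication by $x$, evaluated in level $k$, is a map
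\[
\Sigma^{mq}M(1,j)\longrightarrow\Sigma^{-kq}M(1,j)
\]
which restricts to $x$ on the bottom cell. On $BP$-homology it is $BP_*$-linear and sends $1$ to $v_2^k$. So it is a $v_2^{p^n}$ self-map.
\end{proof}

\begin{proof}[Proof of Proposition B]
Let $f$ be the self-map of Theorem A, and consider the composite
\[
S^{sp^n(p+1)q}\to\Sigma^{sp^n(p+1)q}M(1,j)\xrightarrow{f^s}M(1,j)\to\Sigma^{jq+1}M\to S^{jq+2}.
\]
By the geometric boundary theorem \cite[Theorem 2.3.4]{Rav}, $\beta_{sp^n/j}$ is a permanent cycle which represents this composite up to sign. The class $\beta_{sp^n/j}$ is nonzero by \cite[Theorem 2.6]{MRW}. It is not hit by a differential, since it has filtration $2$ and the first possible differential is $d_{2p-1}$. The composite is killed by $p$ because it comes from $\pi_*M$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Iterating the map of Theorem A shows that (i) implies (ii). Taking the cofiber shows that (ii) implies (iii).

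If (iii) holds, then the ideal $(p,v_1^j,v_2^k)$ is invariant. Write $k=sp^e$ with $p\nmid s$. Then
\[
\eta_R(v_2^k)\equiv v_2^k+s\,v_1^{p^e}v_2^{k-p^e}t_1^{p^{e+1}}\mod (p,v_1^{p^e+1}).
\]
The second term is nonzero modulo $(p,v_1^{p^e+1},v_2^k)$, so invariance forces $j\leqslant p^e$. Since $j>p^{n-1}$, we get $e\geqslant n$, which is (i).
\end{proof}

We end by locating the limit of the method. Theorems \ref{div} and \ref{descent} hold for every $j$, and the hypothesis $j<p^n-p^{n-1}$ is needed only for Lemma \ref{y}. Once $j\geqslant p^n-p^{n-1}$, the complex $Q'$ contains the cell $t^{p^n-1}$, on which $r_{p^n}$ vanishes. Some restriction on $j$ is necessary, since $\beta_{p^n/p^n}$ does not survive. The argument does not decide whether $\beta_{p^n/j}$ survives for $n\geqslant3$ and $p^n-p^{n-1}\leqslant j<p^n$. In particular it neither proves nor refutes the conjecture of \cite{HW} on $\beta_{p^n/p^n-1}$.

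\end{document}
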